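# Turned 1-twist-spun tori are smoothly unknotted

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Boyle's turned 1-twist-spun torus of every knot is smoothly unknotted in $S^4$, answering his question from 1993. The same method shows that Miyazawa's homotopy 4-sphere is standard, as is the Gluck twist of every twist-roll spun knot.

## 1. Introduction

Boyle [Bo] associated to a knot $K\subset S^3$ the $i$-turned $j$-twist-spun torus $T_{K,i,j}\subset S^4$. The torus $T_{K,0,1}$ is unknotted by Zeeman's theorem. Boyle observed that the complement of $T_{K,1,1}$ also has group $\mathbb Z$, and asked whether this torus is unknotted.

Juhász and Powell [JP] proved that it is topologically unknotted. Hughes, Kim and Miller [HKM] proved that its double branched cover is diffeomorphic to $S^2\times S^2$. Both papers leave the smooth question open.

**Theorem A.** For every knot $K\subset S^3$ and every $i$, the torus $T_{K,i,\pm1}$ is smoothly unknotted, that is, it bounds a smoothly embedded solid torus in $S^4$.

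Write $\tau^k\rho^lK$ for the $k$-twist $l$-roll spin of $K$, and let $J$ be the $(-2,3,7)$-pretzel knot. In constructing exotic projective planes, Miyazawa [My, Theorem 4.44] showed that the double cover of $S^4$ branched along $\tau^0\rho^1J$ is a homotopy 4-sphere. Hughes, Kim and Miller [HKM] showed that it becomes standard after one connected sum with $\pm\mathbb{CP}^2$, and asked whether it is $S^4$. Kuhrman [Ku] showed that it is a Gluck twist of $S^4$.

**Theorem B.** Miyazawa's homotopy 4-sphere is diffeomorphic to $S^4$.

This follows from a general criterion, Theorem 6.2. The criterion also removes the unknotting number one hypothesis from the theorem of Naylor and Schwartz [NS].

**Corollary C.** For every knot $K$ and all $k,l\in\mathbb Z$, the Gluck twist of $S^4$ along $\tau^k\rho^lK$ is diffeomorphic to $S^4$.

**Method and credit.** Naylor and Schwartz absorb a crossing change into a single stabilization. They then use Iwase's identification [Iw] of a Gluck twist with a surgery on the stabilized torus. We apply that identification in the other direction. In our setting, the torus surgery that performs a crossing change is a Gluck twist on the belt sphere of a 4-dimensional 1-handle. Moving this 1-handle gives two moves on knots that preserve the 4-manifold (§3). We then show that these two moves realize every crossing change (§4).

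Related uses of 1-handles appear in Baykur–Sunukjian [BS]. The algebra in §4 combines ideas from Milnor's link groups [Mi] and the 4-move invariants of Dąbkowski–Sahi [DS]. We do not need Nakanishi's conjecture that 4-moves alone unknot every knot.

The idea of capping strands with oppositely framed discs is due to Tange [Ta]. He remarks that it trivializes knot surgery in any genus-one achiral Lefschetz fibration with two opposite fishtails, an assertion close to the case $Y=S^3$ of Theorem 2.1 below. His argument, however, uses three disjoint discs with framings $-1,+1,+1$ on parallel curves. These are not available here, since the last two and an annulus would form a sphere of square $2$ in $S^4$. We use only two discs, and none of the results of [Ta].

**Conventions.** Everything is smooth, and knots are oriented. We write $E(K)$ for the exterior of a knot and $\mu$ for its meridian. We use freely that homotopic circles in a 4-manifold are isotopic, and that diffeomorphisms of $T^3$ are isotopic to linear ones.

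## 2. The main technical theorem

Let $\pi:X\to Y$ be a principal circle bundle over a closed oriented 3-manifold, and let $K\subset Y$ be a knot. Put $X_K=\pi^{-1}(E(K))$. The 3-torus $\partial X_K$ carries the fibre class $t$ and the meridian $m$ of the torus $\pi^{-1}(K)$.

Push $m$ into the interior of $X_K$ to get a circle $\gamma$. It has a preferred framing, invariant under rotation of the normal discs of $\pi^{-1}(K)$. Let $W_K^n$ be the result of surgery on $\gamma\subset X_K$, using this framing changed by $n$ twists. Only the parity of $n$ matters.

**Theorem 2.1.** Let $Y$ be $S^3$ or a lens space, with $|\pi_1Y|$ finite and not divisible by $4$. Let $K,K'\subset Y$ be homotopic knots that generate $\pi_1Y$. For every $X$ and $n$, there is a diffeomorphism $W_K^n\to W_{K'}^n$ preserving the boundary classes $t$ and $m$.

A *tube* for $K$ is an embedded cylinder $B=D^2\times[0,1]\subset Y$ with $B\cap K=\{q_+,q_-\}\times[0,1]$, where $q_\pm$ are interior points. The two strands may have either relative orientation. We consider two moves.

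* **4-move.** Give a middle portion of $B$ two full twists.
* **Self-pass.** Let $O$ be a ball meeting $K\cup B$ in exactly two disjoint interior portions $D^2\times I_1$ and $D^2\times I_2$ of the *same* tube $B$, which lie in $O$ as parallel unknotted thickened strands. Push one through the other by a regular homotopy supported in $O$, so that they acquire one full twist about each other.

Write $\sim$ for the equivalence relation generated by these moves and isotopy, and $[K]$ for the class of $K$. Theorem 2.1 is the combination of Propositions 3.1 and 4.5.

## 3. The moves preserve the 4-manifold

**Proposition 3.1.** For any $Y$, $X$ and $n$, if $K\sim K'$, then there is a diffeomorphism $W_K^n\to W_{K'}^n$ preserving $t$ and $m$.

*Proof.* Isotopies of $Y$ lift to bundle isotopies of $X$, so it suffices to treat one move, on a tube $B$.

Let $H$ be the union of $B$ and a thin tubular neighbourhood of $K$. Write $H=H_0\cup h$, where the 1-handle $h=D^2\times I$ is an interior portion of $B$ containing everything that moves, and $H_0=\overline{H\setminus h}$. The move is an embedding $f:H\to Y$ that is the identity near $H_0$ and satisfies $f(K)=K'$.

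Trivialize the bundle over the handlebody $H$, or over $H\cup O$ for a self-pass. Then $F=\mathrm{id}\times f:S^1\times H\to X$ is a bundle embedding. Choose a short closed interval $L\subset S^1$ and put
$$R=(S^1\times H_0)\cup(L\times h).$$
Thus $R$ is $S^1\times H_0$ with one 4-dimensional 1-handle attached.

*Step 1: $F|_R$ is ambiently isotopic to the inclusion.* Up to isotopy relative to its attaching region, an embedded 1-handle is determined by its framed core. A 4-move fixes the core and changes its framing by twice the generator of $\pi_1SO(3)=\mathbb Z/2$. A self-pass is a regular homotopy of the framed core. It becomes an isotopy if we temporarily displace one of the two portions in the $S^1$ direction. Isotopy extension now gives a diffeomorphism $\Phi$ of $X$ with $\Phi|_R=F|_R$.

*Step 2: a framed disc.* Choose the neighbourhood of $K$ that defines $E(K)$ so thin that it lies in the interior of $H$, together with a collar. Let $W_H$ be the part of $W_K^n$ obtained from $S^1\times H$.

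The closure of $(S^1\times H)\setminus R$ is a tubular neighbourhood $\nu\Delta_0$ of the disc
$$\Delta_0=\{\theta_0\}\times D^2\times\{s_0\},\qquad \theta_0\notin L,\quad s_0\in\operatorname{int}I.$$
We claim that $\partial\Delta_0$ bounds a properly embedded disc $\Delta\subset W_H$ that induces the same framing on it as $\Delta_0$ does.

Write the collar of $\partial X_K$ as $S^1_m\times M$, where $M=T^2\times[0,1]$ and $S^1_m$ is the meridional circle. The surgery removes $S^1_m\times\operatorname{int}D^3$, for a ball $D^3\subset \operatorname{int}M$. It glues in $D^2\times S^2$ by the map that rotates $S^2$ about its polar axis $n$ times as $S^1_m$ is traversed.

The disc $\Delta_0$ meets $\pi^{-1}(K)$ twice, and enters the collar along two circles $S^1_m\times\{z_\pm\}$. Delete the two subdiscs of $\Delta_0$ bounded by these circles. Choose disjoint arcs $\alpha_\pm\subset M\setminus\operatorname{int}D^3$ from $z_\pm$ to the two poles $o_\pm\in\partial D^3$. Cap the two circles with the disjoint discs
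$$(S^1_m\times\alpha_\pm)\cup(D^2\times\{o_\pm\}).$$
The result is an embedded disc $\Delta$.

The product normal framing of $\Delta_0$ is $S^1_m$-invariant along the two circles, so it extends invariantly over the annuli. A rotation of $S^2$ turns the oriented tangent planes at the two poles in opposite senses. Hence the obstructions to extending the framing over the two polar discs are $n$ and $-n$. These relative Euler numbers do not depend on how the discs are oriented. Their sum is zero, which proves the claim.

*Step 3: cut and paste.* By Step 2, $\nu\Delta$ and $\nu\Delta_0$ are 2-handles attached to $X\setminus\operatorname{int}(S^1\times H)$ along the same framed circle. Identify them, and put $Z=\overline{W_H\setminus\nu\Delta}$. This identifies one boundary component of $Z$ with $\partial R$; the other is $\partial X_K$. We obtain
$$W_K^n\cong (X\setminus\operatorname{int}R)\cup_{\partial R}Z.$$
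The embedding $F$ carries the torus and framed surgery circle for $K$ to those for $K'$. The same identification of 2-handles therefore gives
$$W_{K'}^n\cong (X\setminus\operatorname{int}F(R))\cup_{F|_{\partial R}}Z.$$
So $\Phi\cup\mathrm{id}_Z$ is a diffeomorphism $W_K^n\to W_{K'}^n$. On the boundary it is the restriction of $F$, which preserves $t$ and $m$. ∎

**Remark.** The disc $\Delta$ compresses the torus $S^1\times\partial D^2\times\{s_0\}$ to the belt sphere of the 1-handle. A single full twist of $B$ is a multiplicity one surgery on this torus, and equally a Gluck twist on this sphere. This is the identification used in [NS].

## 4. The moves realize every crossing change

A *chord* of $K$ is an embedded arc $a$ meeting $K$ exactly in its two endpoints. A small ball around a chord can be given the structure of a tube, with either relative orientation of the strands.

Let $K_a$ be obtained by pushing a thin finger of $K$ along $a$ and through the strand at the far end. This is a crossing change, and every crossing change arises in this way.

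The twisting of the finger is a choice. In the ball around $a$, regard the original tangle as the rational tangle $\infty$. The possible results are then the tangles $k+\frac12$, for $k\in\mathbb Z$. A 4-move on the clasp changes $k+\frac12$ to $k-\frac12$. Hence $[K_a]$ does not depend on this choice.

Fix two short end segments for our chords, with free ends $x,y\in Y\setminus K$. A chord then determines a homotopy class of paths from $x$ to $y$ in $Y\setminus K$, and every class occurs. The group $G=\pi_1(Y\setminus K,x)$ acts transitively on these classes. Let $\mu\in G$ be the meridian at the initial segment.

**Lemma 4.1.** The class $[K_a]$ depends only on the path class of $a$. Moreover, $[K_{\mu a}]=[K_a]$.

*Proof.* Homotopic arcs differ by isotopies and self-crossing changes. The finger lies in a tube around the middle part of $a$, so a self-crossing change of $a$ changes $K_a$ by a self-pass. Rotating the initial segment once around $K$ is an isotopy of chords from $a$ to $\mu a$. ∎

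Define
$$N=\{r\in G:\ [K_{grg^{-1}a}]=[K_a]\text{ for all }g\in G\text{ and all }a\}.$$
This is a normal subgroup of $G$.

**Lemma 4.2.** Suppose one move takes $K$ to $K^*$. Let $V$ be $B$ for a 4-move and $B\cup O$ for a self-pass, and assume that $V$ misses the end segments. If a loop $\omega$ at $x$ in $Y\setminus(K\cup V)$ is null-homotopic in $Y\setminus K^*$, then its class in $G$ lies in $N$.

*Proof.* A regular neighbourhood of $K\cup V$ is a regular neighbourhood of a graph containing $K$. By general position, any $g\in G$ and any path class $a$ have representatives disjoint from $V$. Choose a chord representing $a$ and a chord $a'$ representing $g\omega g^{-1}a$, both in the complement of $V$. They are homotopic in $Y\setminus K^*$.

The move can still be made after pushing a finger along either chord. Applying Lemma 4.1 to $K^*$ gives
$$K_a\sim K^*_a\sim K^*_{a'}\sim K_{a'}.\qquad∎$$

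Call any conjugate of $\mu^{\pm1}$ in $G$ a *meridian*.

**Lemma 4.3.** For all meridians $u,v$ and all $g\in G$,
$$[(uv)^2,u]\in N\qquad\text{and}\qquad[uv,\ g(uv)g^{-1}]\in N.$$

*Proof.* Consider a cylinder containing two vertical strands, possibly thickened. Let $c_1,c_2$ be standard loops around them in the bottom disc, with $c_1c_2$ the boundary loop. Let $c_1'$ be the copy of $c_1$ in the top disc, based along a vertical line in the side. In the complement of the strands, $c_1'=c_1$. After inserting $k$ full twists of the appropriate sign, we have instead $c_1'=(c_1c_2)^kc_1(c_1c_2)^{-k}$. So the loop
$$\omega=(c_1c_2)^kc_1(c_1c_2)^{-k}(c_1')^{-1}$$
lies on the boundary of the cylinder, represents $[(c_1c_2)^k,c_1]$ before the twisting, and is null-homotopic afterwards. Since $N$ is normal, the path joining $\omega$ to $x$ will not matter.

Represent $u$ and $v$ by small meridional circles joined to a common point near $x$ by embedded arcs that are otherwise disjoint. The union of the arcs, extended to $K$, is a chord. Thicken it to a tube $B$, choosing the relative direction of the strands so that $(c_1,c_2)=(u,v)$ up to simultaneous conjugation. Lemma 4.2 for the 4-move on $B$, with $k=2$, gives the first relation.

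The loop around this tube is $c=uv$. Join the side of $B$ to itself by an arc outside $K\cup B$ which, closed up along a vertical line in the side of $B$, represents $g$. Let $O$ be a thin ball containing this arc and the two short portions of $B$ at its ends. The standard loops around these portions are $c$ and $gc^{\pm1}g^{-1}$. Lemma 4.2 for the self-pass in $O$, with $k=1$, shows that they commute modulo $N$. ∎

**Lemma 4.4.** Suppose that $Y$ is $S^3$ or a lens space with finite fundamental group, and that $K$ generates $\pi_1Y$. Then $[K_a]$ depends only on the homotopy class of $a$ in $Y$, relative to its endpoints.

*Proof.* The preimage of $K$ in the universal cover $S^3$ is a single knot. Its group is $G_0=\ker(G\to\pi_1Y)$, with meridian $\mu$. We have $G_0=G_0'\langle\mu\rangle$, where a prime denotes the commutator subgroup. By Lemma 4.1 it suffices to show that $G_0'\subset N$, that is, that $Q=G_0/(G_0\cap N)$ is abelian.

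Let $x_1=\mu,x_2,\dots,x_r$ be Wirtinger generators of $G_0$. Then $Q'$ is the product of the normal closures of the elements $x_ix_1^{-1}$. Each of these normal closures is abelian, by the second relation in Lemma 4.3. A product of finitely many abelian normal subgroups is solvable. So it suffices to show that $A=Q'/Q''$ vanishes.

Write $A$ additively, and let $z$ denote conjugation by $\mu$. The module $A$ is a quotient of the Alexander module of a knot in $S^3$, so
$$(z-1)A=A.$$
Any $s\in A$ therefore has the form $(1-z)b$. In $Q/Q''$, the element $u=s\mu=b\mu b^{-1}$ is the image of a meridian. For any meridian $v$, the first relation in Lemma 4.3 says that $(uv)^2$ commutes with $u$, and hence with $v$.

* For $v=\mu^{-1}$ we have $uv=s$, so $2(z-1)s=0$.
* For $v=\mu$ we have $(uv)^2=((1+z^2)s)\,\mu^4$, so $(1+z^2)(z-1)s=0$.

Thus $2A=0$ and $(1+z^2)A=0$. It follows that
$$A=(z-1)^2A=(1+z^2-2z)A=0.\qquad∎$$

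**Proposition 4.5.** Under the hypotheses of Theorem 2.1, $K\sim K'$.

*Proof.* Homotopic knots differ by isotopies and crossing changes, so we must show that crossing changes preserve the class of a knot.

For a chord $a$ parallel to a short subarc of $K$, a suitably twisted finger performs a nugatory crossing change, so $[K_a]=[K]$. When $Y=S^3$, Lemma 4.4 then gives $[K_a]=[K]$ for every chord. This is the only case needed for Theorem A and Corollary C.

In general, identify $\pi_1Y$ with $\mathbb Z/p$ so that $K$ represents $1$. The *weight* of an oriented chord is the class of the loop that follows $K$ from its initial point to its terminal point and returns along the chord. Every weight occurs, and reversing a chord replaces its weight $w$ by $1-w$.

Two chords of equal weight can be slid to have the same end segments, and are then homotopic in $Y$. By Lemma 4.4, the class $C_w[K]:=[K_a]$ does not depend on the chord $a$ of weight $w$. Such a chord can be chosen disjoint from the support of any given move. Hence $C_w$ is a well-defined operator on the set of $\sim$-classes of knots homotopic to $K$.

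Crossing changes along disjoint chords commute, and each crossing change is undone by one of the same weight. Therefore
$$C_vC_w=C_wC_v,\qquad C_w^2=\mathrm{id},\qquad C_w=C_{1-w},\qquad C_0=C_1=\mathrm{id}.$$

Now take any knot homotopic to $K$, and thicken a chord of weight $v$ to a tube with oppositely directed strands. The knot runs up the tube, traverses a loop of class $v$, and runs back down. Join an upper level of the tube to a lower level by an arc that closes the intervening portion to a loop of class $1$. Perform the self-pass in a ball $O$ around this arc.

The knot visits $O$ four times, at the lower, upper, upper and lower levels in that order. The three loops between consecutive visits have classes $1$, $v$ and $-1$. The self-pass consists of the four crossing changes between a lower and an upper strand. Their weights are $1$, $v+1$, $v-1$ and $-1$. Thus
$$C_1C_{v+1}C_{v-1}C_{-1}=\mathrm{id}.$$
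So $C_{w+2}=C_{-1}C_w$, and hence $C_{w+4}=C_w$, for all $w$. Since $4\nmid p$, every element of $\mathbb Z/p$ is congruent to $0$ or $1$ modulo the subgroup generated by $4$. Every $C_w$ is therefore the identity. ∎

This completes the proof of Theorem 2.1.

## 5. Proof of Theorem A

We recall the definition from [Bo] and [JP, §3]. Place $K$ in the interior of $D^3$ so that it crosses the boundary of a smaller concentric ball $D_0$ at the two poles, and is an unknotted arc outside $D_0$. Let $K_\theta$ be obtained by rotating $K\cap D_0$ through the angle $j\theta$ about the polar axis. Then
$$T_{K,i,j}=\bigcup_\theta\{\theta\}\times K_\theta\ \subset\ (S^1\times D^3)\cup_{\eta_i}(D^2\times S^2)\cong S^4,$$
where $\eta_i$ rotates $\{\theta\}\times S^2$ through the angle $i\theta$. Equivalently, write $S^3=D^3\cup D^3_\infty$, and perform surgery on $S^1\times\{\infty\}\subset S^1\times S^3$ with framing $i$.

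For the unknot $U$, take $U\cap D_0$ to be the axis. Then $T_{U,i,j}=S^1\times U$ bounds a solid torus in $S^1\times D^3$, for every $i$ and $j$.

Now let $j=\pm1$. The arc of $K$ outside $D_0$ is unknotted, so the rotation of $D_0$ extends to a circle action $r_\theta$ on $S^3$ that fixes this arc. The orbit of $\infty$ is a meridian of $K$. The diffeomorphism
$$(\theta,x)\mapsto(\theta,r_{-j\theta}x)$$
of $S^1\times S^3$ carries the torus to $S^1\times K$. It carries the surgery circle to a circle in $S^1\times E(K)$ freely homotopic to $t\mu^{-j}$.

Choose a smooth map $\varphi:E(K)\to S^1$ of degree $j$ on $\mu$. The diffeomorphism
$$(\theta,x)\mapsto(\theta+\varphi(x),x)$$
of $S^1\times E(K)$ sends $t\mapsto t$ and $\mu\mapsto\mu t^j$. Since $j^2=1$, it sends $t\mu^{-j}$ to $\mu^{-j}$. The surgery circle is now isotopic, as an unoriented circle, to the circle $\gamma$ of §2 for the trivial bundle over $S^3$.

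Hence the exterior of $T_{K,i,j}$ is diffeomorphic to $W_K^n$ for some $n$, with the meridian of the torus corresponding to $m+jt$. The two parities of $i$ give the two framings of the surgery circle, and so give both parities of $n$. The same holds for $U$. Choose $i'$ so that the exterior of $T_{U,i',j}$ is identified in this way with $W_U^n$.

Theorem 2.1 gives a diffeomorphism $W_K^n\to W_U^n$ preserving $m+jt$. This is a meridian-preserving diffeomorphism between the two torus exteriors. After an isotopy it is linear on the boundary, so it extends over $T^2\times D^2$, preserving the core torus. Therefore
$$(S^4,T_{K,i,j})\cong(S^4,T_{U,i',j}),$$
and $T_{K,i,j}$ bounds a smooth solid torus. ∎

## 6. Homotopy 4-spheres

Let $P$ be the exterior of the unknotted torus in $S^4$, known as the Montesinos twin, and put
$$\Lambda=\ker\big(H_1(\partial P)\to H_1(P)\big)\cong\mathbb Z^2.$$
Viewed as the exterior of $T_{U,0,0}$, the manifold $P$ is obtained from $S^1\times E(U)\cong T^2\times D^2$ by surgery on $S^1\times\{\infty\}$. In this model $\Lambda$ has the standard basis $e_1,e_2$, where $e_1$ is the $S^1$ factor and $e_2$ is the longitude of $U$. Montesinos [Mo] proved that every matrix in $SL_2(\mathbb Z)$ with even entry sum is induced on $\Lambda$ by a diffeomorphism of $P$.

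**Lemma 6.1.**

1. Surgery on $T^2\times D^2$ along a homologically primitive circle, with either framing, gives $P$.
2. For every primitive $m\in\Lambda$, there is a description of $P$ as in (1) in which the surgery circle is a pushed-in copy of $m$.
3. There is a $T^2$-action on $P$ that acts freely on $\partial P\cong T^3$ by translations.

*Proof.* (1) Up to diffeomorphism, the circle is $S^1\times\{\infty\}\subset S^1\times E(U)$. The two results are the exteriors of the unknotted tori $T_{U,0,0}$ and $T_{U,1,0}$.

(2) Complete $m$ to a positive basis $(m,\ell)$ of $\Lambda$. After adding $m$ to $\ell$ if necessary, $\ell$ has odd coordinate sum. One of the matrices with columns $(m,\ell)$ or $(m+\ell,\ell)$ then has even entry sum. By Montesinos's theorem we may assume that $\ell=e_2$, and that $m$ is $e_1$ or $e_1-e_2$. In either case $m$ is homotopic in $S^1\times E(U)$ to the surgery circle, and hence isotopic to it.

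(3) The unknotted torus is a principal orbit of the standard $T^2$-action on $S^4\subset\mathbb C^2\times\mathbb R$. ∎

**Theorem 6.2.** Let $Y$ and $K$ be as in Theorem 2.1. Let
$$\Sigma=(S^1\times E(K))\cup_\partial P,$$
where the gluing places $\mu+kt$ in $\Lambda$ for some $k\in\mathbb Z$. If $\Sigma$ is a homotopy 4-sphere, then it is diffeomorphic to $S^4$.

*Proof.* Put $m=\mu+kt$. Fill $S^1\times E(K)$ with $T^2\times D^2$ so that $m$ bounds a disc. The circle action extends freely over the filling. This gives a principal circle bundle $X\to Y$ with $X_K=S^1\times E(K)$, in which $\pi^{-1}(K)$ has meridian $m$. By Lemma 6.1(2),
$$\Sigma\cong W_K^n\cup(T^2\times D^2)$$
for some $n$, with $m$ primitive in $H_1(T^2\times D^2)$.

Every element of $\pi_1Y$ is represented by an essential simple closed curve on a Heegaard torus. So $K$ is homotopic to a knot $K'$ on that torus which is a free orbit of a circle subgroup of the standard $T^2$-action on $Y$. By Theorem 2.1 and Lemma 6.1(1),
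$$\Sigma\cong W_{K'}^n\cup(T^2\times D^2)\cong X_{K'}\cup P.$$

We have $H^2(E(K'))\cong H_1(Y,K')=0$, so $X_{K'}\cong S^1\times E(K')$. This piece therefore has a $T^2$-action that acts freely on its boundary by translations. So does $P$. Isotope the gluing map to be linear. The two 2-dimensional subtori of $T^3$ have a circle subgroup in common, and this circle acts smoothly and nontrivially on $\Sigma$.

By Fintushel [Fi] and Pao [Pa], together with the 3-dimensional Poincaré conjecture proved by Perelman, a homotopy 4-sphere with a nontrivial smooth circle action is diffeomorphic to $S^4$. ∎

**Proof of Theorem B.** Let $\widetilde E$ be the double cover of $E(J)$. Let $\tilde\mu$ be the lift of $\mu^2$, and let $\tilde\lambda$ be a lift of the longitude. By the description in [HKM, §2], Miyazawa's sphere is $(S^1\times\widetilde E)\cup P$, glued so that
$$\Lambda=\langle\tilde\mu,\ t-\tilde\lambda\rangle.$$

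Fintushel and Stern [FS] showed that $18$-surgery on $J$ is a lens space. The core of the surgery is isotopic to $\mu$, so it generates the fundamental group. The double cover of this lens space is a lens space $Y$ with $|\pi_1Y|=9$. The preimage $K$ of the core is a knot that generates $\pi_1Y$. Its exterior is $\widetilde E$ and its meridian is $9\tilde\mu+\tilde\lambda$.

Since $9\tilde\mu+\tilde\lambda-t\in\Lambda$, Theorem 6.2 applies. Other orientation conventions only change signs in this class. ∎

**Proof of Corollary C.** By Plotnick's description of twist-roll spinning ([Pl]; see also [HKM, Proposition 2.1]), we can write $S^4=(S^1\times E(K))\cup P$ so that $\tau^k\rho^lK$ is the belt sphere of the surgery defining $P$, and its meridian $e_1$ is glued to $\mu$.

The Gluck twist changes the framing of that surgery. By Lemma 6.1(1), the result is again of the form $(S^1\times E(K))\cup P$ with $\mu\in\Lambda$. It is a homotopy sphere, so Theorem 6.2 applies with $Y=S^3$. ∎

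We note two further consequences.

* Each of Gompf's twisted doubles $\mathcal D_{m,n}(K)$ is either $S^4$ or the Gluck twist of a roll spin of $K$ [NS]. So all of them are standard, for every knot $K$.
* Akhmedov's homotopy spheres $\Sigma_B(K)$ [Ak, §4.1] are unions of $S^1\times E(K)$ with the exterior of a turned 1-twist-spun torus, in which $\mu$ is null-homologous. By Theorems A and 6.2, they are standard.
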